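\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\head}{head}

\title{Maintaining Locality of Reference Optimally:\\ Cache-Oblivious B-Trees for Every Block Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sorted array has ideal locality of reference: any $K$ consecutive elements can be read with $O(1+K/B)$ block transfers, whatever the block size $B$. Keeping an array sorted is expensive, however. In linear space, every deterministic algorithm needs $\Omega(\log^2 N)$ moves per update. Cache-oblivious B-trees with optimal scans have relied on sorted arrays since their introduction in 2000, and they match ordinary B-trees only when $B$ is large enough. Must locality cost as much as sortedness? We show that it need not. We give a deterministic, linear-space, cache-oblivious dictionary with worst-case $O(\log_B N)$ searches, worst-case $O(1+K/B)$ scans and amortized $O(\log_B N)$ updates, for every $B$. It rests on an unsorted layout, built from expander graphs, that keeps a list local at all scales with $O(\log N)$ amortized moves per update. We also prove that $\Omega(\log N)$ moves are necessary for such a layout, even with randomization, unbounded space and advance knowledge of the updates.
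\end{abstract}

\section{Introduction}

The time that a computer takes to access a memory location depends heavily on which locations it has accessed recently. The Disk Access Model~\cite{AV88} describes this with two parameters: data moves in blocks of $B$ words between a large memory and a cache of $M$ words, and only block transfers are counted. A \emph{cache-oblivious} algorithm~\cite{FLPR12} is analyzed in the same way but knows neither parameter, so its analysis applies to all levels of a memory hierarchy at once.

Afshani, Iacono, Jayapaul, Karsin and Sitchinava~\cite{AIJKS22} asked for algorithms that are optimal on every machine that rewards locality of reference. They priced an access by a concave function of its distance from earlier accesses, and observed that each such \emph{locality function} is a non-negative combination of the costs of individual block sizes. A bound that holds for all block sizes therefore carries over to all combinations. Here it matters that the bound holds for \emph{all} block sizes, because a locality function may put weight on any of them, and the natural ones put weight on the smallest.

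For the most basic dynamic problem, such a bound has been missing. A B-tree~\cite{BM72} that knows $B$ stores $N$ keys in linear space, searches and updates them with $O(\log_B N)$ transfers, and scans $K$ consecutive keys with $O(1+K/B)$ transfers. The cache-oblivious B-tree of Bender, Demaine and Farach-Colton~\cite{BDF05} and its simplifications~\cite{BDIW04,BFJ02} match the search and scan bounds, but an update costs
\[
O\!\left(\log_B N+\frac{\log^2 N}{B}\right)
\]
amortized transfers. This matches the B-tree only for $B=\Omega(\log N\log\log N)$. The second term can be removed by giving up the scan bound~\cite{BDF05,BCR02}.

\para{Maintaining locality of reference.}
The second term is the cost of keeping the keys in sorted order in an array of size $O(N)$, a task known as \emph{list labeling}~\cite{IKR81}. Bul\'anek, Kouck\'y and Saks~\cite{BKS15} proved that deterministic list labeling requires $\Omega(\log^2 N)$ amortized moves, so no better deterministic sorted array exists. Randomization helps against an oblivious adversary~\cite{BCFKKW22,BCFKKKS24}. The latter paper achieves $O(\log N\operatorname{polyloglog}N)$ expected moves, and so matches the B-tree in expectation once $B\ge\operatorname{polyloglog}N$.

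A scan, however, does not need the array to be sorted. It needs only that any $K$ consecutive elements lie in a constant number of memory intervals of length $K$. We call such a layout \emph{local}, and we determine the cost of maintaining one.

\subsection{Our Results.}

We show that a local layout can be maintained deterministically, in linear space, with $O(\log N)$ amortized moves and time per update (Theorem~\ref{t:layout}). This gives a cache-oblivious linked list with worst-case $O(1+K/B)$ scans and amortized $O(1+(\log N)/B)$ updates (Theorem~\ref{t:list}). It also gives our main result, a cache-oblivious dictionary with the search, scan, update and space bounds of a B-tree for every block size (Theorem~\ref{t:main}). The table compares cache-oblivious dictionaries that have linear space, $O(\log_B N)$ searches and worst-case $O(1+K/B)$ scans.

\begin{center}
\begin{tabular}{llll}
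\hline
 & Amortized update & Matches the B-tree for & Deterministic\\
\hline
\cite{BDF05,BDIW04,BFJ02} & $O(\log_B N+\frac{\log^2N}{B})$ & $B=\Omega(\log N\log\log N)$ & yes\\[3pt]
\cite{BCFKKKS24} & $O(\log_B N+\frac{\log N\operatorname{polyloglog}N}{B})$ & $B\ge\operatorname{polyloglog}N$ & no\\[3pt]
Theorem~\ref{t:main} & $O(\log_B N)$ & every $B$ & yes\\
\hline
\end{tabular}
\end{center}

We then show that the logarithm is necessary. On one explicit sequence of insertions, every algorithm that stores each element in one place and keeps the layout local makes $\Omega(\log N)$ amortized moves (Theorem~\ref{t:lower}). The algorithm may be randomized, may know the sequence, and may use any amount of memory. Thus the deterministic cost of locality is $\Theta(\log N)$. It lies strictly between the $\Theta(1)$ that suffices for one known block size and the $\Theta(\log^2N)$ of a sorted array.

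The idea behind the upper bound is as follows. To spend $O(1)$ per scale, we would like to give every rebuilt part of the list a constant factor of spare room and then leave it alone. In a sorted array these factors multiply over the $\log N$ scales. But most spare room is empty at any moment, so we treat it as a sparsely used virtual address space and \emph{fold} it into a physical space ten times smaller, which cancels the factor. To preserve locality, each virtual interval may go to only a constant number of physical intervals, consistently across scales. Collisions can be resolved because these choices form an expander at every scale. Section~\ref{s:fold} solves the folding problem, Section~\ref{s:layout} builds the layout, Section~\ref{s:co} derives the cache-oblivious structures, and Section~\ref{s:lower} proves the lower bound.

The results are asymptotic, and the constants that come from the expander are far too large for practice. Our scans keep a constant number of blocks in the cache, so we make no claim about the single-block (``memoryless'') model of~\cite{AIJKS22}.

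\subsection{Example application: updates under address translation.}

Afshani et al.\ model virtual address translation by a logarithmic locality function. For distances $1\le x\le N$ we have $\sum_{j=0}^{\log N}\min(1,x/2^j)=\Theta(\log(x+1))$, so this function gives equal weight to every block size $B=2^j$. Consider, accordingly, a hierarchy with one cache for each of these block sizes, in which every miss costs $1$. A search in a static van Emde Boas layout costs
\[
O\Bigl(\sum_{j=0}^{\log N}\frac{\log N}{j+1}\Bigr)=O(\log N\log\log N).
\]
For the earlier deterministic dictionaries, the update bound also contains $\sum_j(\log^2N)/2^j=\Theta(\log^2N)$. The term that is negligible for disk blocks is now the dominant one. By Corollary~\ref{c:weights}, our dictionary performs an update at amortized cost $O(\log N\log\log N)$, the same as a static search, and scans $K$ keys at cost $O(K+\log N)$.

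\subsection{Related work.}

The closest earlier work is that of Bender, Cole, Demaine and Farach-Colton~\cite{BCDF02}, who studied the cache-oblivious list problem and already used unsorted layouts. They obtain $O(1+(\log\log N)^{2+\varepsilon}/B)$ amortized updates if a scan may cost an extra $O(B^\varepsilon)$ transfers, and $O(1)$ amortized updates if scans are amortized too and may rewrite the list. Theorem~\ref{t:lower} shows that some such relaxation is unavoidable. Online sorting with recourse~\cite{ABDPVZ26} relaxes list labeling in another way, by bounding the total difference between adjacent array entries. Write-optimized dictionaries~\cite{BFFFKN07,BDFILM10} use buffering to make insertions cheaper than searches, which is a different goal. Among them, the shuttle tree~\cite{BFFFKN07} has B-tree range queries and retains the $(\log^2N)/B$ term.

Several of our tools are borrowed. Partial rebuilding is classical~\cite{Ove83}, and grouping $\Theta(\log N)$ elements into a chunk is used in~\cite{BDF05}. Reserving a vertex of an expander once too many of its neighbors are in use comes from nonblocking networks~\cite{FFP88,ALM96}. Assigning each edge of a sparse graph to an endpoint is the orientation problem of~\cite{BF99}, and towers of expanding lifts are studied in~\cite{BL06}. Our contribution is to run such a scheme on all levels of a tower at once, for requests of different sizes, and to use it to stop spare room from compounding.

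The $\Omega(\log N)$ lower bound for randomized list labeling~\cite{BKS13} needs sorted order, polynomial space and an online algorithm, and ours needs none of these. Its generations of insertions resemble arguments on dynamic indexability~\cite{Yi12}, and it adds up costs over a tree of time intervals in the manner of~\cite{PD06}. Separations between cache-oblivious and cache-aware algorithms are also known for sorting and permuting~\cite{BF03} and for the space of range reporting~\cite{AHZ09}. Our motivation comes from~\cite{AIJKS22}, but our proofs do not use its theorems.

\section{Preliminaries}

\subsection{Models of computation}

Our algorithms run on a word RAM. An element occupies $O(1)$ words, and keys are only compared and copied. We write $N$ for the current number of elements, $\log N$ for $\log_2\max(N,2)$, and $\log_B N$ for $1+\log N/\log_2(B+1)$. In particular, $1+(\log N)/B\le\log_BN$ for every integer $B\ge1$.

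We count transfers in the ideal-cache model~\cite{FLPR12} and assume $M\ge c_0B$ for an absolute constant $c_0$. After doubling $c_0$, the same asymptotic bounds hold for least-recently-used (LRU) replacement~\cite{ST85}. They also hold for all $B$ under the usual tall-cache assumption $M\ge B^2$. Indeed, that assumption implies $M\ge c_0B$ when $B\ge c_0$, and for $B<c_0$ our transfer bounds follow from our bounds on running time.

In the \emph{list problem}, an \emph{update} deletes a given element, or inserts a new element next to a given one or into the empty list. A \emph{scan} reads $K$ consecutive elements in order, starting from a given one. As in list labeling, an element is given by its current address, and the structure reports the elements that it moves. A \emph{dictionary} stores a list sorted by key. It supports scans, searches for the predecessor of a key, and insertions and deletions by key.

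\subsection{Local layouts}

We divide memory into \emph{cells} of equal size. A \emph{layout} assigns the elements of a list to distinct cells, and a \emph{move} changes the cell of one element. A \emph{window of length $K$} is a set of $K$ consecutive cells.

\begin{definition}
A layout is \emph{$C$-local} if, for every $K\ge1$, any $K$ or fewer consecutive elements of the list are covered by $C$ windows of length $K$.
\end{definition}

Optimal scans require such a layout: take $B$ to be the power of two with $K\le B<2K$, and consider the $O(1)$ blocks that a scan of the $K$ elements loads into an empty cache. The next lemma is the converse.

\begin{lemma}\label{l:scan}
In a $C$-local layout with cells of $w$ words, reading the cells of $K$ consecutive elements in list order takes $O(C(1+Kw/B))$ transfers, provided that $M\ge2CB$.
\end{lemma}
\begin{proof}
If $B<w$, each cell costs $O(w/B)$. Otherwise, split the elements into groups of $\lfloor B/w\rfloor$. A group lies in $C$ intervals of at most $B$ words, and hence in at most $2C$ blocks, which fit in the cache together.
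\end{proof}

\subsection{Expanders on the levels of a tree}

Let $T_k$ be the tree whose nodes at depth $j$, for $0\le j\le k$, form the set $V_j=(\Z/2^j\Z)^2$. The parent of a node is its reduction modulo $2^{j-1}$. This is a complete $4$-ary tree, and we fix a left-to-right order of the children of each node. We say that $u$ is \emph{below} $v$ if $u$ is in the subtree of $v$, possibly with $u=v$. A node $v$ of depth $j$ has $s(v)=4^{k-j}$ leaves below it.

Consider the eight maps that send $(x,y)$ to
\[
(x\pm2y,\,y),\qquad (x\pm(2y+1),\,y),\qquad (x,\,y\pm2x),\qquad (x,\,y\pm(2x+1)).
\]
They form four inverse pairs and commute with reduction, so they are automorphisms of $T_k$. They define the Margulis--Gabber--Galil expanders, for which we use the following known bound.

\begin{theorem}[{\cite{GG81,JM87}; see \cite[Section 8]{HLW06}}]\label{t:gg}
For every $n$, let $A$ be the average of the permutation matrices of these eight maps on $(\Z/n\Z)^2$. On the space orthogonal to the constant vectors, every eigenvalue of the symmetric matrix $A$ is at most $5\sqrt2/8$.
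\end{theorem}

Throughout the paper,
\[
d=8^{43},\qquad t=d/32,
\]
and $g_1,\dots,g_d$ are all compositions of $43$ of the eight maps, listed with multiplicity. A \emph{label} is a pair $\lambda=(i,\pm)$ with $1\le i\le d$, and $g_\lambda=g_i^{\pm1}$. For $v\in V_j$ and $S\subseteq V_j$, let $\deg(v,S)$ be the number of labels $\lambda$ with $g_\lambda(v)\in S$.

\begin{lemma}\label{l:sparse}
If $S\subseteq V_j$ and $|S|\le4^j/128$, then $\sum_{v\in S}\deg(v,S)\le t|S|$.
\end{lemma}
\begin{proof}
Since $43$ is odd and $(5\sqrt2/8)^6<1/2$, the eigenvalues of $A^{43}$ orthogonal to the constants are at most $1/128$. Hence
\[
\sum_{v\in S}\deg(v,S)=2d\,\langle\one_S,A^{43}\one_S\rangle\le2d\left(\frac{|S|^2}{4^j}+\frac{|S|}{128}\right)\le t|S|.\qedhere
\]
\end{proof}

Call $U\subseteq V_j$ \emph{closed} if $\deg(v,U)<t$ for all $v\in V_j\setminus U$. The \emph{closure} $\cl(S)$ is the smallest closed set containing $S$. It is obtained by repeatedly adding any node that has degree at least $t$ into the current set.

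\begin{lemma}\label{l:closure}
If $S\subseteq V_j$ and $|S|\le4^j/384$, then $|\cl(S)|\le2|S|$.
\end{lemma}
\begin{proof}
The empty set is closed, so let $S\neq\emptyset$. If the claim fails, stop the process at a set $U$ of size $2|S|+1\le4^j/128$. Each added node increases the sum of degrees within the set by at least $2t$, because $g_{(i,\pm)}(v)=u$ implies $g_{(i,\mp)}(u)=v$. The sum for $U$ is therefore at least $2t(|S|+1)>t|U|$, contradicting Lemma~\ref{l:sparse}.
\end{proof}

\section{Folding a sparse address space}\label{s:fold}

We begin with an allocation problem that does not involve lists. The \emph{virtual space} consists of $d$ copies of $T_k$, with nodes $(i,v)$ for $1\le i\le d$. The \emph{physical space} consists of $3t<d/10$ copies, called \emph{tracks}, with nodes $(\tau,u)$ for $1\le\tau\le3t$. Depth, $s(\cdot)$ and ``below'' refer to the copy that contains the node. Two nodes \emph{overlap} if one is below the other.

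A sequence of \emph{requests} arrives online. Each is a virtual node that is not below any earlier request, and it \emph{cancels} the earlier requests below it. The requests that have not been cancelled are \emph{live}, and no two of them overlap. The sequence is \emph{sparse} if at most $4^k/768$ virtual leaves are below requests.

The \emph{endpoints} of a request $(i,v)$ are the nodes $v$ and $g_i(v)$ of $T_k$. A \emph{valid placement} puts each live request at a physical node $(\tau,u)$, where $u$ is one of its endpoints, so that no two of the chosen physical nodes overlap. Placing a request $x$ costs $s(x)$, and we pay this again whenever we place it anew.

We bound the cost in terms of the following quantity. Let $W_j$ be the number of virtual leaves that are below some request, live or cancelled, of depth at least $j$. Put
\[
\Phi=\sum_{j=0}^kW_j.
\]
Equivalently, $\Phi=\sum_z(j(z)+1)$, where $z$ ranges over the virtual leaves below requests, and $j(z)$ is the depth of the first, and hence deepest, request above $z$.

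\subsection{Active nodes}

Fix a sparse sequence. At any time, a node of $T_k$ is a \emph{seed} if it is below an endpoint of some request made so far. Let $S_j$ be the set of seeds of depth $j$, and let $U_j=\cl(S_j)$. We call the nodes of $U_j$ \emph{active}. These sets only grow.

\begin{lemma}\label{l:active}
The active nodes have the following properties.
\begin{enumerate}
\item[(a)] $|U_j|\le4^j/128$. In particular, the root is never active.
\item[(b)] The children of an active node are active.
\item[(c)] Each $U_j$ can be kept in a linear order, with new nodes appended at the end, so that for every $w\in U_j$ there are fewer than $2t$ labels $\lambda$ for which $g_\lambda(w)$ is active and not later than $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The endpoints of a cancelled request are below those of a live one. A live request $x$ contributes at most $2s(x)/4^{k-j}$ seeds of depth $j$. By sparseness, $|S_j|\le4^j/384$, and Lemma~\ref{l:closure} applies.

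(b) Let $P$ be the set of nodes of depth $j-1$ all of whose children are active. It contains $S_{j-1}$. Suppose that $\deg(v,P)\ge t$. For each child $v'$ of $v$, the node $g_\lambda(v')$ is a child of $g_\lambda(v)$, so $\deg(v',U_j)\ge t$ and $v'$ is active. Hence $v\in P$. Thus $P$ is closed and contains $U_{j-1}$.

(c) Let $F$ be the set of nodes that one request adds to $U_j$. Each has degree less than $t$ into the previous $U_j$, since that set was closed. By (a) and Lemma~\ref{l:sparse}, every non-empty $F'\subseteq F$ contains a node $w$ with $\deg(w,F')\le t$. Starting with $F'=F$, repeatedly remove such a node, and append the nodes of $F$ in the reverse order of removal.
\end{proof}

A \emph{head} is an active node whose parent is not active. By (b), every active node $u$ is below exactly one head, which we denote by $\head(u)$. Over time, $\head(u)$ can only move upwards. One head is \emph{junior} to another if it is deeper, or if it has the same depth and comes later in the order of (c).

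\para{The placement rule.}
A request goes to the endpoint with the junior head. Precisely, let $(i,v)$ be live, and let $w=\head(v)$ and $w'=\head(g_i(v))$.
\begin{itemize}
\item If $w=w'$ or $w$ is junior to $w'$, then $w$ \emph{hosts} the request at $v$ under the label $(i,+)$.
\item Otherwise, $w'$ hosts it at $g_i(v)$ under the label $(i,-)$.
\end{itemize}
The first time that a head uses a label, it gives that label a track that it has not given to any other label. A request hosted at $u$ is placed at $(\tau,u)$, where $\tau$ is the track that its host gave to its label.

When a request arrives, we update the active sets and place the new request. We also place anew every live request for which the head of an endpoint has changed. The rule then holds for all live requests. It remains to see that there are enough tracks.

\begin{lemma}\label{l:labels}
During the whole time that it is a head, a node uses fewer than $3t$ labels.
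\end{lemma}
\begin{proof}
Let $w$ be a head of depth $j$, with parent $p$. Suppose that it hosts a request at $u$ under $\lambda$. The other endpoint is $g_\lambda(u)$, whose ancestor of depth $j$ is $g_\lambda(w)$. By the rule, $\head(g_\lambda(u))$ has depth at most $j$.

If its depth is $j$, then it equals $g_\lambda(w)$ and is not later than $w$. By Lemma~\ref{l:active}(c), fewer than $2t$ labels arise in this way.

If its depth is less than $j$, then $g_\lambda(p)$ is active, and it stays active. At the last time at which $w$ is a head, $p$ lies outside the closed set $U_{j-1}$. So fewer than $t$ labels ever arise in this way.
\end{proof}

\subsection{Main result.}

\begin{theorem}\label{t:fold}
For every sparse sequence of requests, the rule maintains a valid placement at total cost at most $3\Phi$. It can be implemented in $O(4^k)$ words and $O(4^k+\Phi)$ total time.
\end{theorem}
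\begin{proof}
By Lemma~\ref{l:labels}, the rule is well defined. Suppose that two live requests are placed at overlapping nodes $(\tau,u_1)$ and $(\tau,u_2)$. Then $\head(u_1)=\head(u_2)$, so the requests have the same host. As they have the same track, they have the same label $(i,\pm)$. They are therefore $(i,u_1)$ and $(i,u_2)$, or else $(i,g_i^{-1}(u_1))$ and $(i,g_i^{-1}(u_2))$. In both cases they overlap, which is impossible for distinct live requests.

Charge the cost of placing a request to the virtual leaves below it, one unit each. Fix such a leaf $z=(i,z')$. The successive requests above $z$ have decreasing depths, so there are at most $j(z)+1$ of them. Whichever of them is live, the heads of its endpoints are $\head(z')$ and $\head(g_i(z'))$. Both have depth at most $j(z)$ after the first of these requests, and each change of a head decreases its depth. Thus $z$ is charged at most $2j(z)$ further times. Summing over $z$ gives at most $3\Phi$.

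The implementation is given in Appendix~\ref{a:time}.
\end{proof}

\section{Maintaining a local layout}\label{s:layout}

We now build the layout. A part of the list is written out contiguously and then left in place. Subintervals that receive many updates are moved to an annex, where they are stored recursively, and Theorem~\ref{t:fold} manages the annex.

\subsection{Runs}

A \emph{run} stores an interval of the list, called its \emph{contents}. It is built from $n$ elements inside $2n$ consecutive cells. The elements are written in order into the first $n$ cells, which form the \emph{base}. If $n<5d$, the run is \emph{small} and has no further structure.

Otherwise the run is \emph{large}. Choose $k\ge0$ so that $m=d\,4^k$ satisfies $5m\le n<20m$. The run has its own instance of the folding problem, with this value of $k$. Order the leaves of each space by copy and then from left to right. Divide the elements, in order, among the $m$ virtual leaves, giving between $5$ and $20$ to each. The base is followed by the \emph{annex}, which has $50$ cells for each physical leaf, in order. Its size is $150\,t\,4^k<5m\le n$, so it fits. A physical node $(\tau,u)$ corresponds to a window of $50s(u)$ cells, and nodes that do not overlap have disjoint windows.

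Each virtual node $x$ has a counter $c(x)$, initially $0$. The node is \emph{hot} if $c(x)\ge s(x)$, and \emph{cold} otherwise. It is \emph{visible} if it has no hot proper ancestor. A visible node that is hot or a leaf is a \emph{terminal}, so each virtual leaf is below exactly one terminal. We maintain the following representation.
\begin{itemize}
\item A cold terminal is a leaf. Its contents are its original elements, which are still in the base.
\item The hot terminals are the live requests. The contents of a hot terminal are stored in a \emph{child run}, inside the window at which the request is placed.
\item The contents of a visible node are the concatenation of the contents of the terminals below it. The contents of the run are the concatenation over all its terminals.
\end{itemize}
The whole list is the contents of a \emph{top run}, which starts at cell $0$. The \emph{age} of a large run is the sum of the counters of its $d$ virtual roots. The run is \emph{expired} if its age exceeds $4^k/768$.

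\para{Updates.}
An insertion into the empty list builds a new top run. Any other update deletes an element $y$ or inserts an element next to $y$. Let $R_0,\dots,R_r$ be the runs whose contents include $y$, starting with the top run. We say that the update \emph{passes through} them. In each large $R_a$, let $x_a$ be the terminal whose contents include $y$. We regard the update as changing the contents of these terminals, and we increment the counters of every $x_a$ and its ancestors.

Let $R$ be the first of $R_0,\dots,R_r$ that is small, is expired, or has a node that has just become hot. It exists, because if $R_r$ is large, then $x_r$ is a leaf that has just become hot. There are two cases.

\medskip\noindent\textbf{Case 1:} $R$ is small or expired.
Replace $R$ by a new run built from its updated contents, starting at the same cell.

\medskip\noindent\textbf{Case 2:} $R$ is large and not expired.
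Let $x$ be the highest node of $R$ that has just become hot. It is now a terminal. Request $x$, and build a child run from its updated contents in the window that it receives. For every other request that is placed anew, build a new child run from its contents in its new window.

\medskip
In both cases, we first move all the elements concerned to a scratch array and discard the runs being replaced, together with all runs nested in them. In Case~2 the request is legal: all earlier requests were already hot, whereas $x$ and its ancestors were cold. It cancels exactly the former hot terminals below $x$. The next lemma shows that the requests are sparse and that every child run fits in its window, since $2\cdot24s(x)\le50s(x)$. We write $n(\cdot)$ for the current size of the contents.

\begin{lemma}\label{l:size}
In a large run that is not expired, every visible node $x$ satisfies $s(x)\le n(x)\le24s(x)$, and at most $4^k/768$ virtual leaves are below hot terminals.
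\end{lemma}
\begin{proof}
Counters never decrease, so a visible node has always been visible. Its counter is thus the number of updates made to its contents since the run was built. If $x$ is cold, then $c(x)<s(x)$. If $x$ is hot, then it is not a root, because the age is less than $4^k$. Its parent $p$ is cold, so $c(x)\le c(p)<4s(x)$. Initially $5s(x)\le n(x)\le20s(x)$, and the first claim follows.

Distinct terminals count disjoint sets of updates. Over the hot terminals, $\sum s(x)\le\sum c(x)$ is therefore at most the age.
\end{proof}

\subsection{Locality}

\begin{lemma}\label{l:local}
After every update the layout is $C$-local, where $C=50(6t+1)(24d+2)$.
\end{lemma}
\begin{proof}
After an update, no run is expired. Form a tree $\mathcal H$ whose vertices are the runs, their visible nodes, and the elements. The children of a large run are its $d$ virtual roots. The children of a visible node that is not a terminal are its four children. The only child of a hot terminal is its child run. The children of a cold terminal or of a small run are its elements. Each vertex $X$ represents an interval of $n(X)$ list elements.

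First, $n(X)\le24d\cdot n(Y)$ whenever $Y$ is a child of $X$. For a large run this holds because, by Lemma~\ref{l:size}, each root has between $4^k$ and $24\cdot4^k$ elements. In the other cases the ratio is at most $96$, $1$, $20$ and $5d$, respectively.

Second, the elements of $X$ are covered by $6t+1$ windows of length $50n(X)$. This is clear for elements and small runs. A large run lies in fewer than $40m$ consecutive cells and has at least $m$ elements. Now let $X=(i,v)$ be a visible node. Its elements in the base lie in one window of length $20s(v)$. Each of its other elements lies in the window of a live request $(i,v')$ with $v'$ below $v$. That request is placed at $v'$ or $g_i(v')$ on some track. Since $g_i$ is an automorphism, $g_i(v')$ is below $g_i(v)$. These elements are thus covered by the windows of the $6t$ physical nodes
\[
(\tau,v)\quad\text{and}\quad(\tau,g_i(v)),\qquad1\le\tau\le3t,
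\]
each of length $50s(v)\le50n(X)$. The count does not grow with the depth of nesting, because a child run and all runs nested in it occupy a single window.

Finally, take at most $K$ consecutive elements. If $N\le K$, apply the second fact to the top run. Otherwise, consider the highest vertices of $\mathcal H$ with at most $K$ elements. They partition the list into intervals, each with more than $K/(24d)$ elements by the first fact. The given elements meet at most $24d+2$ of these intervals, and each interval is covered by $50(6t+1)$ windows of length $K$.
\end{proof}

\subsection{Main result.}

The \emph{depth} of an update in a large run is the depth of the terminal through which it passed. We show that a run charges an update in proportion to this depth, and that the depths add up to $O(\log N)$.

\begin{lemma}\label{l:phi}
For the requests made during the life of a large run, $\Phi\le\sum(j+1)$, where the sum is over the updates that passed through the run and $j$ is the depth of the update in it.
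\end{lemma}
\begin{proof}
Fix $j$, and take the highest requests among those of depth at least $j$. They do not overlap, and they have $W_j$ leaves below them in total. When such a node $x$ was requested, $c(x)\ge s(x)$. Each update counted by $c(x)$ passed through a terminal below $x$. It therefore has depth at least $j$ and is counted by no other of these nodes. So $W_j$ is at most the number of updates of depth at least $j$. Now sum over $j$.
\end{proof}

\begin{lemma}\label{l:chain}
If an update to a list of $N$ elements has depths $j_0,\dots,j_p$ in the large runs through which it passes, then $\sum_a(j_a+1)\le\log_4N$.
\end{lemma}
\begin{proof}
Let $m_a$ be the number of virtual leaves of $R_a$. For $a<p$, the run $R_{a+1}$ was built from at most $24s(x_a)$ elements. Hence $5m_{a+1}\le24m_a/(d\,4^{j_a})$, which gives $4^{j_a+1}\le m_a/m_{a+1}$. Also $4^{j_p+1}\le d\,4^{j_p}\le m_p$. Multiplying, we get $\prod_a4^{j_a+1}\le m_0$, and $m_0\le N$ by Lemma~\ref{l:size}.
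\end{proof}

\begin{theorem}\label{t:layout}
There is an absolute constant $C$ and a deterministic algorithm that maintains a $C$-local layout of a list in $O(N)$ cells, using $O(N)$ auxiliary words. After initialization in linear time, an insertion or deletion takes $O(\log N)$ amortized moves and time.
\end{theorem}
\begin{proof}
Locality is Lemma~\ref{l:local}. The top run occupies at most $40N$ cells, and the scratch array needs $O(N)$. A run built from $n$ elements has $O(n)$ auxiliary words: its counters, its folding instance, links to its parent terminal and child runs, and the run and virtual leaf of each base cell. The bases of the existing runs are disjoint, so these words fit in a parallel array with $O(1)$ words per cell. The links let us find the runs $R_a$ and increment the counters in $O(1+\sum_a(j_a+1))$ time.

A subtree of $\mathcal H$ with $n$ elements has $O(n)$ vertices. Collecting $n$ elements and building a run from them therefore takes $O(n)$ moves and time. We include in this the $O(4^k)$ term of Theorem~\ref{t:fold} for the new run, which covers that term for its whole life.

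In Case~1, a small run costs $O(1)$. An expired run of age $e$ has at most $20m+e$ elements, and $m<768\,d\,e$. So we can charge $O(1)$ to each update that passed through it.

In Case~2, each placement of a request $x$ builds a run from at most $24s(x)$ elements. By Theorem~\ref{t:fold}, all occurrences of Case~2 in one run cost $O(\Phi)$ moves and time together. By Lemma~\ref{l:phi}, we can charge $O(j+1)$ to each update that has depth $j$ in that run.

Each update is thus charged $O(1+\sum_a(j_a+1))$ in total, which is $O(\log N)$ by Lemma~\ref{l:chain}.
\end{proof}

\section{Cache-oblivious lists and B-trees}\label{s:co}

The algorithm of Theorem~\ref{t:layout} produces a local layout, but its own accesses need not be local. We handle this by running it on chunks of $\Theta(\log N)$ elements. It is then invoked so rarely that each of its steps can be charged a full transfer.

\subsection{Chunks}

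\begin{theorem}\label{t:list}
There is a deterministic cache-oblivious list that uses $O(N)$ space, scans $K$ elements with $O(1+K/B)$ transfers in the worst case, and performs updates with $O(1+(\log N)/B)$ amortized transfers. A scan takes $O(K)$ time, and an update takes $O(\log N)$ amortized time.
\end{theorem}
\begin{proof}
We work in epochs. An epoch that starts with $N_0$ elements lasts for $\lfloor N_0/2\rfloor$ updates and uses $L=\lceil\log N_0\rceil$. If $N_0$ is below a suitable constant, we use a plain array and rebuild it after every update. All arrays are allocated when the epoch starts.

Divide the list into \emph{chunks} of between $2L$ and $4L$ consecutive elements. A chunk is stored in one cell of $\Theta(L)$ words. The cell has room for $6L$ elements, kept contiguously and in order, and it also holds their number and the addresses of the two neighboring chunks. The list of chunks is laid out by Theorem~\ref{t:layout}, in $O(N_0/L)$ cells and hence $O(N)$ words.

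An update shifts elements within one chunk, with $O(1+L/B)$ transfers. If the size of the chunk reaches $L$ or $6L$, we pool it with a neighbor. The pool has $n$ elements, where $2L\le n\le12L$, and we cut it into $\lfloor n/(2L)\rfloor$ nearly equal chunks, each with between $2L$ and $4L$ elements. This takes $O(1)$ updates to the list of chunks. A chunk receives at least $L$ updates before it triggers pooling, so there are $O(1/L)$ amortized chunk updates per update.

By Theorem~\ref{t:layout}, an update therefore causes $O(1)$ amortized chunk moves and $O(1)$ amortized steps of other work. A step costs $O(1)$ transfers. A chunk move copies one cell and corrects the addresses held by its two neighbors, with $O(1+L/B)$ transfers and $O(L)$ time.

A scan reads parts of at most two chunks, each part contiguous, and at most $K/L$ whole chunks. By Lemma~\ref{l:scan} with $w=\Theta(L)$, it costs $O(1+K/B)$. Finally, starting an epoch takes one scan and the construction of $O(N_0/L)$ chunks, which is within the amortized bound.
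\end{proof}

\subsection{Main result.}

To search among the chunks we use an existing dictionary as an index. Brodal, Fagerberg and Jacob~\cite{BFJ02} give a deterministic, linear-space, cache-oblivious search tree on $n$ keys with the following bounds. A search takes $O(\log_Bn)$ transfers and $O(\log n)$ time in the worst case. An update takes $O(\log_Bn+(\log^2n)/B)$ transfers and $O(\log^2n)$ time, amortized.

\begin{theorem}\label{t:main}
There is a deterministic cache-oblivious dictionary that uses $O(N)$ space and, for every block size $B$, supports
\begin{itemize}
\item searches with $O(\log_BN)$ transfers in the worst case;
\item scans of $K$ keys with $O(1+K/B)$ transfers in the worst case, and hence range queries with $O(\log_BN+K/B)$ transfers;
\item insertions and deletions with $O(\log_BN)$ amortized transfers.
\end{itemize}
A search takes $O(\log N)$ time, a scan $O(K)$ time, and an update $O(\log N)$ amortized time.
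\end{theorem}
\begin{proof}
Keep the keys, in sorted order, in the list of Theorem~\ref{t:list}. Each chunk also stores a \emph{separator}, which is at most each of its keys and greater than all keys of earlier chunks. The first separator is $-\infty$. When a pool is cut, its first chunk inherits the first separator of the pool, and every other chunk takes its smallest key. The index stores the separators, each with the address of its chunk.

A search finds the last separator that does not exceed the query, and reads that chunk and the preceding one. It costs $O(\log_BN+L/B)$, which is $O(\log_BN)$.

An update finds its chunk in the same way and then updates the list, with $O(1+L/B)=O(\log_BN)$ amortized transfers. Afterwards it repairs the index. For each chunk that has moved, we search for its separator and overwrite the address. There are $O(1)$ amortized chunk moves per update, so this costs $O(\log_BN)$. For each chunk that was created or destroyed, we update the index. There are $O(1/L)$ of these per update, including those at the start of an epoch, so their amortized cost is
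\[
O\!\left(\frac1L\Bigl(\log_BN+\frac{\log^2N}{B}\Bigr)\right)=O(\log_BN).
\]
The same counts give the time bounds.
\end{proof}

The constants in Theorem~\ref{t:main} do not depend on $B$, so we may add its bounds with arbitrary non-negative weights, in the spirit of~\cite{AIJKS22}.

\begin{corollary}\label{c:weights}
Consider finitely many LRU caches, where cache $j$ has block size $2^j$ and size at least $4^j$, and a miss in it costs $\alpha_j\ge0$. The dictionary of Theorem~\ref{t:main} has search cost and amortized update cost $O(\sum_j\alpha_j\log_{2^j}N)$, and scan cost $O(\sum_j\alpha_j(1+K/2^j))$. The constants do not depend on the weights.
\end{corollary}

Each term of these sums is the bound of a B-tree tuned to that one cache.

\section{Necessity of logarithmic update cost}\label{s:lower}

In this section an algorithm stores each element in exactly one cell of an unbounded memory, and block and cache sizes are measured in cells. The algorithm may be randomized and may know the updates in advance. For an integer $C\ge1$, we assume only the following.
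\begin{quote}
$(\ast)$ After each update, for every power of two $b$ and any $b$ consecutive elements, the expected number of aligned blocks of size $b$ that contain these elements is at most $C$.
\end{quote}
Every $O(1)$-local layout satisfies $(\ast)$ for some constant $C$. So does every cache-oblivious list in this model whose scans cost $O(1+K/B)$ expected transfers from an empty cache, however large the cache is.

\para{The insertion sequence.}
Let $G=4C$, let $q\ge16C$ be a power of two, and let $D=q^{2G}$. A \emph{phase of order $h$} inserts $D^h$ elements into a prescribed gap of the list. A phase of order $0$ is a single insertion. A phase of order $h\ge1$ creates $D$ \emph{pieces}, numbered $0,\dots,D-1$ in list order. Each piece is created by a phase of order $h-1$, in the gap determined by its number. The \emph{generation} of piece $p$ is the least $a\in\{1,\dots,G\}$ such that $q^{G-a}$ divides $p$. The pieces are created in order of generation, and from left to right within a generation.

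Each generation is thus spread evenly among the earlier ones, and is much too large to fit in the blocks that they occupy. If nothing moves, a typical interval of the list ends up in a different block for almost every generation.

In a given phase, let $X_a$ be the set of elements of generation $a$, and let $\theta_a$ be the time at which the last of them has been inserted. An element of $X_a$ is \emph{displaced} in the phase if its cells at times $\theta_a$ and $\theta_G$ differ.

\begin{lemma}\label{l:phase}
Under $(\ast)$, the expected number of elements displaced in a phase of order $h\ge1$ is at least $q^{-G}D^h$.
\end{lemma}
\begin{proof}
Let $b=q^GD^{h-1}=q^{-G}D^h$. At time $\theta_a$, the set $X_1\cup\dots\cup X_a$ consists of $n_a=q^ab$ consecutive elements, and $|X_a|\ge n_a/2\ge b$. Let $Z_a$ be the union of the aligned blocks of size $n_a$ that contain these elements at that time. By $(\ast)$, $\E|Z_a|\le Cn_a$. Put
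\[
Y_a=Z_a\setminus(Z_1\cup\dots\cup Z_{a-1}).
\]
The sets $Y_a$ are disjoint, and each is a union of aligned blocks of size $b$. The expected number of elements of $X_a$ outside $Y_a$ at time $\theta_a$ is at most
\[
\sum_{f<a}\E|Z_f|\le\frac{2Cn_a}{q}\le\frac{n_a}{8}\le\frac{|X_a|}{4}.
\]
Let $\mu_a$ be the expected fraction of $X_a$ that is displaced. At time $\theta_G$, the expected fraction of $X_a$ in $Y_a$ is then at least $3/4-\mu_a$.

At time $\theta_G$, divide the pieces into $q^G$ groups of $q^G$ consecutive pieces. A group consists of $b$ consecutive elements. The generation of piece $p$ depends only on $p\bmod q^G$, so all groups contain the same number of elements of $X_a$. Hence the expected fraction of groups with an element in $Y_a$ is at least $3/4-\mu_a$. A group occupies a different block of size $b$ for each set $Y_a$ that it meets. Averaging $(\ast)$ over the groups gives
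\[
C\ge\sum_{a=1}^G\Bigl(\frac34-\mu_a\Bigr)=3C-\sum_{a=1}^G\mu_a.
\]
The expected number of displaced elements is therefore $\sum_a\mu_a|X_a|\ge2Cb\ge b$.
\end{proof}

For transfers we make the usual indivisibility assumption~\cite{AV88}: an element can be moved only while it is in the cache.

\begin{theorem}\label{t:lower}
For every $C$ and $N$ there is a sequence of $N$ insertions into the empty list on which every algorithm satisfying $(\ast)$ makes $\Omega(N\log N)$ moves in expectation. Moreover, for all $B$ and $M$ with $N/M$ sufficiently large, it makes $\Omega(\frac NB\log\frac NM)$ transfers in expectation. The constants depend only on $C$.
\end{theorem}
\begin{proof}
Losing a constant factor, we may assume that $N=D^H$, and we use one phase of order $H$. For each $h$ with $1\le h\le H$, it contains $N/D^h$ phases of order $h$.

Fix an element. It is inserted during exactly one phase of each order. If it is displaced in its phase of order $h$, then it moves during the corresponding interval $(\theta_a,\theta_G]$. This interval starts no earlier than the end of its phase of order $h-1$, and it ends with its phase of order $h$. The intervals for different $h$ are thus disjoint, and no move is counted twice. By Lemma~\ref{l:phase}, the expected number of moves is at least $q^{-G}NH$.

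At each time $\theta_a$, at most $M$ elements are in the cache. Every other displaced element of $X_a$ is loaded during $(\theta_a,\theta_G]$. A phase of order $h$ therefore accounts for at least $q^{-G}D^h-GM$ loads of elements in expectation, and again none is counted twice. This is at least $q^{-G}D^h/2$ whenever $D^h\ge2Gq^GM$, which holds for $\log_D(N/M)-O(1)$ values of $h$. One transfer loads at most $B$ elements, and the bound follows.
\end{proof}

The number of moves in Theorem~\ref{t:layout} is therefore optimal in this model. So is the $(\log N)/B$ term of Theorem~\ref{t:list}, whenever $M\le N^{1-\varepsilon}$ for a fixed $\varepsilon>0$. A list that knows $B$ can keep every block at least half full and perform updates with $O(1)$ transfers. For constant $B$, then, obliviousness costs a factor of $\Theta(\log N)$ in the list problem.

\section{Conclusion}

Sorted order has been the standard way to keep a dynamic list local at every scale, and it is more than locality requires. Allowing an interval to occupy a constant number of windows lowers the deterministic cost from $\Theta(\log^2N)$ to $\Theta(\log N)$ moves. A dictionary can absorb this remaining cost in the cost of searching. As a result, one deterministic structure has the bounds of a B-tree at every block size, and under every weighting of the block sizes.

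Three questions remain. Our update bounds are amortized, and we do not know whether they can be made worst-case; one obstacle is that a single request can activate many nodes. Our lower bound does not cover structures that keep several copies of an element. Finally, it would be useful to know how small the number of windows can be made while updates stay logarithmic.

\appendix
\section{Deferred proofs}\label{a:time}

\subsection{Running time in Theorem~\ref{t:fold}}

Recall that $d$ is a constant. For each node $v$ of $T_k$ we tabulate its parent, its children, its left-to-right position and all the nodes $g_\lambda(v)$. The node also stores whether it is a seed, whether it is active, the value $\deg(v,U_j)$, and its position in the order of Lemma~\ref{l:active}(c). A head stores the tracks that it has given out, and a doubly linked list with one entry for each endpoint of a live request below it. A live request stores its placement, its two heads and its two list entries. All of this takes $O(4^k)$ words and is initialized in $O(4^k)$ time.

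A new request $x$ of depth $j$ is processed in four steps.
\begin{enumerate}
\item Traverse the virtual subtree of $x$ and unlink the cancelled requests. This takes $O(s(x))$ time, which is covered by the cost of placing $x$.

\item Mark the new seeds by searching downwards from the two endpoints, stopping at existing seeds. Only the $k-j+1\le s(x)$ depths from $j$ to $k$ can change. At each of them, compute the new closure with a queue of nodes whose degree has reached $t$. Order the new nodes as in Lemma~\ref{l:active}(c), with a queue of nodes whose degree into the remaining new nodes is at most $t$. Both procedures take constant time per new seed or newly active node. A node becomes a seed once and active once, so this work totals $O(4^k)$.

\item Compute the head of each newly active node, in order of increasing depth. By Lemma~\ref{l:active}(b), its parent is either inactive or newly active, so this takes constant time per node. The nodes that have ceased to be heads are exactly the previously active children of newly active nodes. Move their list entries to their new heads, and then apply the placement rule to the requests concerned. At most two entries are moved for each request that is placed anew, so the time is covered by the cost of the placements.

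\item Find the heads of the endpoints of $x$ by walking upwards, and place $x$. This takes $O(j+1)$ time. For each $j'$, the requests of depth at least $j'$ are distinct nodes in disjoint complete $4$-ary trees with $W_{j'}$ leaves in total, so there are at most $\frac43W_{j'}$ of them. The sum of $j+1$ over all requests is therefore at most $\frac43\Phi$.
\end{enumerate}
The placements cost at most $3\Phi$, so the total time is $O(4^k+\Phi)$. \qed

\end{document}
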